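# The exponential rate of mixing for (2+1)-dimensional SOS surfaces above a wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caputo, Lubetzky, Martinelli, Sly and Toninelli proved that the Glauber dynamics of the low-temperature $(2+1)$D Solid-On-Solid model above a wall, on an $L\times L$ box, has mixing time between $e^{cL}$ and $e^{L/c}$. We determine $\log T_{\rm MIX}$ up to $o(L)$, with no exceptional side lengths. The ratio $L^{-1}\log T_{\rm MIX}$ does not converge. It approaches an explicit periodic function of $\log L$, expressed through the Wulff shape of a step. Depending on $L$, the slowest transition is either the nucleation of the top layer or the collapse of an extra layer that is absent at equilibrium. The proof combines a large deviation principle for the macroscopic height profile with a Poincaré inequality for configurations of nearly equal profile.

## 1. Introduction

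Let $\Lambda=\{1,\dots,L\}^2$. The Solid-On-Solid (SOS) model with a floor at $0$, a ceiling at $n^+$ and zero boundary conditions is the distribution
$$\pi(\eta)\propto e^{-\beta\mathcal H(\eta)},\qquad \mathcal H(\eta)=\sum_{x\sim y}|\eta_x-\eta_y|,$$
on functions $\eta:\mathbb Z^2\to\{0,\dots,n^+\}$ that vanish off $\Lambda$. Each step of its Glauber dynamics resamples the height at a uniformly chosen site, given all the others.

For large $\beta$ the floor repels the surface to a height of order $\log L$, as shown by Bricmont, El Mellouki and Fröhlich [4]. Caputo, Lubetzky, Martinelli, Sly and Toninelli [5] located it within $O(1)$ of $H=\lfloor\frac1{4\beta}\log L\rfloor$. Their main theorem is that
$$e^{cL}\le T_{\rm MIX}\le e^{L/c}\qquad\text{for }\log L\le n^+\le L. \tag{1.1}$$

Much has since been learned about equilibrium, including the limit shape [6, 11], the critical window in which a new layer appears [11], and the fluctuations of the level lines [10]. For the dynamics in an external field, Gheissari and Lubetzky [17], extending [9], found the logarithm of the inverse gap up to polylogarithmic factors in a range of metastable regimes. To our knowledge, (1.1) has remained the best estimate for the model above. The closest sharp result is that of Schonmann and Shlosman [23] on nucleation in the infinite-volume 2D Ising model in a vanishing field.

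Our answer involves two quantities of the model without walls, whose infinite-volume measure we call $\hat\pi$. The first is
$$m_h=\hat\pi(\eta_0=h).$$
By [6, Lemma 2.4], $e^{4\beta h}m_h$ converges to a positive constant.

The second is the step free energy. Take a dual path with displacement $v\in\mathbb Z^2$. On each bond $xy$ that it crosses, with $x$ on its left, replace $|\eta_x-\eta_y|$ by $|\eta_x-\eta_y-1|$. Let $G(v)$ be the factor by which this changes the partition function, in the infinite-volume limit. Then $\tau(v)=-\lim_n\frac1n\log G(nv)$ extends to a norm on $\mathbb R^2$ (Lemma B.2). Set
$$\tau_0=\tau(1,0),\qquad W=\{z:z\cdot v\le\tau(v)\ \ \forall v\},\qquad \lambda_c=2\tau_0+\sqrt{|W|},$$
where $|W|$ is the area of the Wulff shape $W$, and define
$$\Delta(\lambda)=\frac{\min\{|W|,\ (\lambda-2\tau_0)_+^2\}}{\lambda}.$$

**Theorem 1.** *Fix $\beta$ sufficiently large. As $L\to\infty$, uniformly in $\log L\le n^+\le L$,*
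$$\frac1L\log T_{\rm MIX}=\max_{h\ge1}\Delta(Lm_h)+o(1).$$
*The same holds for the relaxation time $T_{\rm REL}$.*

Up to $o(1)$, the right side is a continuous function of $\log L$ with period $4\beta$. Its extreme values give
$$\limsup_{L\to\infty}\frac{\log T_{\rm MIX}}L=\frac{|W|}{2\tau_0+\sqrt{|W|}},\qquad 
\liminf_{L\to\infty}\frac{\log T_{\rm MIX}}L=\frac{e^{-4\beta}|W|}{2\tau_0+e^{-2\beta}\sqrt{|W|}}.$$
As $\beta\to\infty$, these are asymptotic to $\beta$ and $2\beta e^{-4\beta}$, respectively.

### 1.1. Metastability and critical droplets

Rescale $\Lambda$ to the unit square $Q$. For $A\subset Q$ let $\operatorname{Per}(A)$ be its perimeter in $\mathbb R^2$, measured with $\tau$. A layer at height $h$ that occupies $A$ has free energy $L(\operatorname{Per}(A)-\lambda|A|)$, where $\lambda=Lm_h$.

For $\lambda>2\tau_0$ this functional has two wells: the empty set, and a square with rounded corners. They are separated by the critical droplet $W/\lambda$. The first well has depth $|W|/\lambda$ and the second has depth $(\lambda-2\tau_0)^2/\lambda$. The depths agree at $\lambda_c$, the equilibrium threshold of [6], and $\Delta(\lambda)$ is the smaller of the two. In particular, when $2\tau_0<\lambda<\lambda_c$ the layer is absent at equilibrium, yet it can determine the mixing time.

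We also identify the time needed to build each of the top layers. Let $\mathcal T_h$ be the first time at which more than $\frac9{10}L^2$ sites have height at least $h$.

**Theorem 2.** *Fix $\beta$ sufficiently large and start from the all-zero configuration. Along any sequence with $L\to\infty$ and $Lm_h\to\lambda\in(\lambda_c,\infty)$, we have $m_h\log\mathcal T_h\to|W|$ in probability.*

Both theorems rest on an equilibrium result. Put $s=\lceil\log^2L\rceil$ and $b=s^2$, and call $x+[-b,b]^2$ the *window* of $x$. The *profile* of $\eta$ is
$$u_\eta(y)=\bigl(\text{median of $\eta$ on the window of }\lceil Ly\rceil\bigr)-H,\qquad y\in Q.$$
It lies in the Polish space $\mathcal X$ of measurable $u:Q\to\mathbb Z$, with metric $\rho(u,v)=|\{u\ne v\}|$. Suppose that $Lm_H\to\lambda_0$, and put
$$\lambda_k=e^{-4\beta k}\lambda_0,\qquad \mathcal F_k(A)=\operatorname{Per}(A)-\lambda_k|A|,\qquad 
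\mathcal J(u)=\sum_{k\in\mathbb Z}\Bigl(\mathcal F_k(\{u\ge k\})-\min_{A\subset Q}\mathcal F_k(A)\Bigr).$$

**Theorem 3.** *Fix $\beta$ sufficiently large and let $\log L\le n^+\le\infty$. Along any sequence with $Lm_H\to\lambda_0$, the law of $u_\eta$ under $\pi$ satisfies the large deviation principle in $\mathcal X$ with speed $L$ and good rate function $\mathcal J$.*

### 1.2. Methods

*Equilibrium estimates.* About $\log L$ level lines interact near the boundary. We avoid computing their interaction by taking a subsequential rate function and finding how it changes when one layer is removed or added. Removal uses the four functions theorem; monotonicity was used to control interacting level lines in [6, 7]. Addition places a new level line in generic position. The estimate for a single line follows the $L^1$ approach [2, 8] to the Wulff construction [14], and the area term is the one identified in [5, 6]. The variational problem for one layer is that of Schonmann and Shlosman [22].

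*Equilibration times: lower bounds.* The area of a layer changes slowly, so Theorem 3 provides a bottleneck.

*Equilibration times: upper bounds.* We turn one of two independent samples into the other by exchanging their disagreement components one at a time, an operation that goes back to [24]. Inside a component we order the sites by weighted planar separators. The resulting congestion is exponential only in the $\ell^2$ norm of the disagreement on one component. This gives a Poincaré inequality with constant $e^{\varepsilon L}$ on small balls of $\mathcal X$.

Chaining these balls yields the critical depth of $\mathcal J$, as in the theory of simulated annealing [19]. Finally, a comparison of vertically shifted chains reduces arbitrary initial states to initial laws of density $e^{O(L)}$. We do not use (1.1).

### 1.3. Related open problems

Our proofs need large $\beta$, and it is natural to expect Theorem 1 throughout the rigid phase. Theorem 2 should also hold for $h\sim aH$ with $0<a<1$, where [5] gives the order of $\log\mathcal T_h$; we treat only $h=H-O(1)$. We obtain no rate for the error in Theorem 1. Its size is related to relaxation within one well, for which the analogous Ising problem with plus boundary conditions is the subject of [16].

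## 2. Definitions and tools

Throughout, $\beta$ is fixed and large, and $C,c>0$ may depend on it. Distances are in the sup norm. By passing to subsequences we may assume that $Lm_H\to\lambda_0$. With $p_j=\hat\pi(\eta_0<-j)$, we then have
$$Lm_{H+k}\to\lambda_k,\qquad Lp_{H+k}\to U(k):=\sum_{j>k}\lambda_j,\qquad \max_h\Delta(Lm_h)\to\Delta_*:=\max_k\Delta(\lambda_k).$$
An event is *negligible* if its probability is $e^{-\omega(L)}$.

### 2.1. Glauber dynamics

Auxiliary statements allow $n^+=\infty$, in which case $\pi$ is also denoted by $\Pi$. Let $P_x$ be conditional expectation given the heights off $x$. The kernel and the Dirichlet form are
$$P=L^{-2}\sum_xP_x,\qquad \mathcal E(g)=L^{-2}\sum_x\pi\bigl((g-P_xg)^2\bigr).$$
We let $T_{\rm REL}=\sup_g\operatorname{Var}_\pi(g)/\mathcal E(g)$, and $T_{\rm MIX}$ is the first time at which the worst-case total variation distance is at most $1/2e$. From [5, Section 2.1 and Lemma 3.2], for $\log L\le n^+\le L$,
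$$T_{\rm REL}-1\le T_{\rm MIX}\le CL^3T_{\rm REL},\qquad \|\pi-\Pi\|\le CL^{2-2\beta}. \tag{2.1}$$

### 2.2. Monotonicity

Chains whose initial states, boundary conditions, floors and ceilings are ordered can be coupled so as to remain ordered.

Let $\hat\pi^j_V$ be the measure on a box $V$ with boundary height $j$ and no walls. Let $\Lambda'$ be the box of side $3L$ concentric with $\Lambda$, and define the unnormalized measure
$$\mu_k=\hat\pi_{\Lambda'}^{H+k}(\,\cdot\,\cap\{\eta\ge0\}).$$
Since $\mathcal H(\eta\wedge\eta')+\mathcal H(\eta\vee\eta')\le\mathcal H(\eta)+\mathcal H(\eta')$, the four functions theorem [1] gives
$$\Pi(\mathcal A)\,\mu_k(\mathcal B)\le\Pi(\mathcal A\wedge\mathcal B)\,\mu_k(\mathcal A\vee\mathcal B) \tag{2.2}$$
for all events $\mathcal A,\mathcal B$. Here $\mathcal A\wedge\mathcal B=\{\eta\wedge\eta':\eta\in\mathcal A,\eta'\in\mathcal B\}$, and similarly for $\vee$. In particular, $\Pi$ is stochastically dominated by the normalization of $\mu_k$.

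The next lemma is a form of the argument for [5, Theorem 3.1]. Put $N(\eta)=\sum_{x\in\Lambda}e^{-4\beta\eta_x}$.

**Lemma 2.1.** *For all $M>0$, $\ \pi(N\ge ML)\le 2e^{(4\beta-cM)L}$.*

*Proof.* Given $\eta$ and $A\subset\Lambda$, set the heights on $A$ to $0$ and add $1$ on $\Lambda\setminus A$. This map is injective, and it increases $\mathcal H$ by at most $4L+4\sum_{x\in A}(\eta_x+1)$. Summing over $A$ gives
$$\Pi\Bigl(\prod_x(1+e^{-4\beta(\eta_x+1)})\Bigr)\le e^{4\beta L}.$$
Now apply Markov's inequality and $\pi\le2\Pi$. ∎

### 2.3. Clusters and regular configurations

A *flow* $X$ is a finitely supported, antisymmetric, integer function on oriented dual edges. Its *mass* is $\|X\|=\sum_e|X_e|$, summed over unoriented edges, and $V(X)$ is the vertex set of its support.

Rotating the gradient identifies finitely supported height functions $\phi_X$ with divergence-free flows $X$. We have $\mathcal H(\phi_X)=\|X\|$, and the discrete Sobolev inequality gives $\|\phi_X\|_2\le\|X\|$.

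A *cluster* is a nonzero divergence-free flow with connected support. Under $\hat\pi_V^j$ the clusters of $\eta-j$ form a gas of vertex-disjoint polymers with activities $e^{-\beta\|X\|}$ [3]. A cluster is *small* if its mass is at most $s$, and *large* otherwise. We write $\Gamma$ for the sum of the large clusters, so that
$$\eta=j+\phi_\Gamma+\tilde\eta,\qquad \tilde\eta=\sum_{X\text{ small}}\phi_X .$$
At most $C^m$ connected flows of mass $m$ contain a given vertex, with $C$ absolute. Hence, for $V\in\{\Lambda,\Lambda'\}$,
$$\hat\pi^j_V(\Gamma)\le e^{-\beta\|\Gamma\|},\qquad \sum_\Gamma e^{-\beta\|\Gamma\|/2}=1+o(1). \tag{2.3}$$

Let $\zeta_x=\sum_{X\text{ small}}|\phi_X(x)|$, and call $x$ *covered* if $\zeta_x>0$. A site is *pure* if it is farther than $2b$ from $V(\Gamma)$ and from the boundary of the box, and at most $1\%$ of its window is covered. A configuration is *regular* if
$$\|\Gamma\|\le L\log^2L,\qquad \#\{\text{impure sites}\}\le L^{7/4},\qquad \sum_x\zeta_x^4\le L^2 .$$

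At a pure site $x$, at least $99\%$ of the window has height $j+\phi_\Gamma(x)$. So for regular $\eta,\eta'$ the following hold outside a set of area $o(1)$:

- $u_\eta$ is the rescaling of $j+\phi_\Gamma-H$.
- $u_{\eta\wedge\eta'}=u_\eta\wedge u_{\eta'}$ and $u_{\eta\vee\eta'}=u_\eta\vee u_{\eta'}$.
- If $\sigma$ is a *hybrid* of $\eta,\eta'$, meaning that $\sigma_x\in\{\eta_x,\eta'_x\}$ for all $x$, then $u_\sigma=u_\eta$ wherever $u_\eta=u_{\eta'}$.

**Lemma 2.2.** *Irregular configurations are negligible under $\hat\pi^j_{\Lambda'}$ and under $\pi$. Outside a $\pi\otimes\pi$-negligible set of pairs, every connected component of $\{\eta\ne\eta'\}$ has at most $(\rho(u_\eta,u_{\eta'})+o(1))L^2$ sites.*

The proof is in Appendix A.

### 2.4. The variational problem

The norm $\tau$ has the symmetries of the lattice, so $W$ is inscribed in $[-\tau_0,\tau_0]^2$. Put $\kappa=4\tau_0^2-|W|\ge0$. Following [22], define an increasing family $K_t\subset Q$ with $|K_t|=t\in[0,1]$ in two stages.

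- First take $rW$, centered in $Q$, with $r$ increasing from $0$ to $1/(2\tau_0)$. It has area $r^2|W|$ and perimeter $2r|W|$.
- Then take the union of all translates of $rW$ inside $Q$, with $r$ decreasing back to $0$. It has area $1-\kappa r^2$ and perimeter $4\tau_0-2\kappa r$.

**Lemma 2.3** (cf. [22]). *If $A\subset Q$ and $|A|=t$, then $\operatorname{Per}(A)\ge\operatorname{Per}(K_t)$.*

*Proof.* By approximation we may take $A$ polygonal. Steiner symmetrization in the two axes of $Q$ does not increase $\operatorname{Per}$, because $\tau$ is convex and reflection invariant. So assume that $A$ is an $a_1\times a_2$ rectangle with four corners cut off by monotone arcs.

Put one corner at the origin, and let its arc join $(0,y_0)$ to $(x_0,0)$ and cut off area $q$. For $\lambda>0$ set $z_2(x)=(\tau_0-\lambda x)_+$ and $z_1(x)=\max\{z:(z,z_2(x))\in W\}$. The $\tau$-length of the arc is at least
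$$\int z_1|dx|+z_2|dy|\ \ge\ \tau_0(x_0+y_0)-\frac{\kappa}{4\lambda}-\lambda q .$$
Sum over the corners and optimize in $\lambda$. With $a=\sqrt{a_1a_2}$ this gives
$$\operatorname{Per}(A)\ge4\tau_0a-2\sqrt{\kappa(a^2-t)}.$$
The minimum over $a\in[\sqrt t,1]$ is attained at $a=1\wedge2\tau_0\sqrt{t/|W|}$, and it equals $\operatorname{Per}(K_t)$. ∎

Let $f_\lambda(t)=\operatorname{Per}(K_t)-\lambda t$. If $\lambda\le2\tau_0$, this function is increasing. Otherwise it increases up to $t^c=|W|/\lambda^2$, decreases up to $t^p=1-\kappa/\lambda^2$, and then increases. Moreover,
$$f_\lambda(0)=0,\qquad f_\lambda(t^c)=\frac{|W|}\lambda,\qquad f_\lambda(t^c)-f_\lambda(t^p)=\frac{(\lambda-2\tau_0)^2}{\lambda}. \tag{2.4}$$

Put $t_k=t^p(\lambda_k)$ if $\lambda_k\ge\lambda_c$, and $t_k=0$ otherwise. The sets $K_{t_k}$ minimize $\mathcal F_k$ and are nested. They are therefore the level sets of a profile $u_*$ with $\mathcal J(u_*)=0$. For $\lambda_k\ge\lambda_c$ we have $\mathcal F_k(Q)-\min\mathcal F_k=\kappa/\lambda_k$, which is summable. It follows that constants have finite $\mathcal J$, and that the values of $\mathcal J$ at the truncations of $u$ converge to $\mathcal J(u)$.

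**Lemma 2.4.** *If $\mathcal J(u)<\infty$ and $u,u_*\le k_1$, there is a continuous path from $u$ to $u_*$ in $\{v\le k_1:\ \mathcal J(v)\le\mathcal J(u)+\Delta_*\}$.*

*Proof.* Perimeter is submodular. With $f=f_{\lambda_k}$, Lemma 2.3 and (2.4) give
$$\begin{aligned}\mathcal F_k(A\cup K_t)-\mathcal F_k(A)&\le f(t)-\min_{[0,t]}f\le\Delta(\lambda_k)&&(t\le t_k),\\
\mathcal F_k(A\cap K_t)-\mathcal F_k(A)&\le f(t)-\min_{[t,1]}f\le\Delta(\lambda_k)&&(t\ge t_k).\end{aligned}$$
Both middle terms vanish at $t=t_k$.

First go through the levels in increasing order. At level $k$, replace the level set $A$ by $A\cup K_t$, with $t$ running from $0$ to $t_k$. This leads to $u\vee u_*$. Then go through the levels in decreasing order, replacing $A$ by $A\cap K_t$, with $t$ running from $1$ to $t_k$.

The level sets stay nested, and no completed stage increases $\mathcal J$. The stages below level $k$ change the profile only on $\{u<k\}\cup\{u_*<k\}$, whose area tends to $0$ as $k\to-\infty$. So the stages form a continuous path. ∎

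## 3. Equilibrium results

Let $\mathcal C_k$ be the set of regular, nonnegative configurations on $\Lambda'$ with boundary height $H+k$ that have no large cluster and satisfy $\eta\le\log L$ on $\Lambda$. For $A\subset Q$, let $E_r(A)$ be the event that the rescaling of $\phi_\Gamma$ differs from $\mathbf 1_A$ on area at most $r$. The next two propositions are proved in Section 7.

**Proposition 3.1.** *Fix $k_0$ with $3U(k_0)<1$. For each fixed $k$:*

(a) $\mu_k(\mathcal C_k)\ge e^{-9U(k)L-o(L)}$.

(b) *If $k\ge k_0$ and $\varepsilon\ge0$, then* $\mu_k(\|\Gamma\|\ge\varepsilon L)\le e^{-(9U(k)+\varepsilon)L+o(L)}$.

(c) *For every measurable $A\subset Q$,*
$$\lim_{r\to0}\limsup_{L\to\infty}L^{-1}\log\mu_k(E_r(A))\le-9U(k)-\mathcal F_{k+1}(A).$$

**Proposition 3.2.** *Suppose that along some sequence the profile satisfies a large deviation principle under $\Pi$ with rate function $I$. If $A\subset Q$, and $I(u)$ and $\operatorname{Per}(A)$ are finite, then*
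$$I(u+\mathbf 1_A)\le I(u)+\operatorname{Per}(A)-\int_A\lambda_{u(y)+1}\,dy .$$

By (2.2) and parts (a) and (b), every event $\mathcal A$ satisfies
$$\Pi(\mathcal A\wedge\mathcal C_k)\ge e^{-o(L)}\,\Pi(\mathcal A)\qquad(k\ge k_0). \tag{3.1}$$

*Proof of Theorem 3 given Propositions 3.1 and 3.2.* We first take $n^+=\infty$.

**Step 1: exponential tightness.** We have $|\{u_\eta<k\}|\le2e^{4\beta k}N(\eta)/L+o(1)$. So Lemma 2.1 controls the low levels, and it suffices to treat $u_\eta\vee k$ for fixed $k$.

Consider the integer functions $\phi$ supported in $[-1,2]^2$ with total variation at most $M$. The restrictions of $k+\phi$ to $Q$ form a compact subset of $\mathcal X$. Let $\mathcal A$ consist of the regular $\eta$ for which $u_\eta\vee k$ is farther than $r$ from this set. Every element of $\mathcal A\vee\mathcal C_k$ is irregular or has $\|\Gamma\|>ML$. By (2.2), (2.3) and (a),
$$\Pi(\mathcal A)\le e^{(9U(k)-M)L+o(L)}.$$

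This proves exponential tightness. Hence every subsequence has a further subsequence satisfying a large deviation principle with a good rate function $I$ [15, Lemma 3.3 and Theorem 3.7]. We must show that $I=\mathcal J$.

**Step 2: removing layers.** Write $A_j=\{u\ge j\}$. Let $\mathcal A$ be the set of regular $\eta$ with $\rho(u_\eta,u)<r$. Letting $r\to0$ in (3.1) gives $I(u)\ge I(u\wedge k)$ for $k\ge k_0$.

Now let $k$ be arbitrary and $u\le k+1$. The regular elements of $\mathcal A\vee\mathcal C_k$ lie in $E_{2r}(A_{k+1})$. So (2.2), (a) and (c) give $I(u)\ge I(u\wedge k)+\mathcal F_{k+1}(A_{k+1})$. Iterating, we obtain for all $u$ and $k$
$$I(u)\ge I(u\wedge k)+\sum_{j>k}\mathcal F_j(A_j). \tag{3.2}$$

**Step 3: identification.** Let $I(u)<\infty$. Applying Proposition 3.2 $n$ times with $A=Q$ gives
$$I(u+n)\le I(u)+4\tau_0n-(1-e^{-4\beta n})\int_QU(u).$$
In particular $\int_QU(u)<\infty$. Now apply (3.2) to $u+n$ with $k=0$. As $n\to\infty$,
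$$\begin{aligned}I((u+n)\wedge0)&\le I(u)-\Bigl[\sum_{j>-n}\operatorname{Per}(A_j)-4\tau_0n+\int_QU(u\vee(-n))-U(0)\Bigr]+o(1)\\&=I(u)-\mathcal J(u\vee(-n))+\mathcal J(0)+o(1).\end{aligned}$$
Since $(u+n)\wedge0\to0$, lower semicontinuity shows that $c_0:=I(0)-\mathcal J(0)$ is finite and that $I\ge\mathcal J+c_0$.

Conversely, let $|v|\le n$ and $\mathcal J(v)<\infty$. Build $v$ from the constant $-n$, one layer at a time. Proposition 3.2, followed by (3.2) for the constant $0$, gives
$$I(v)-\mathcal J(v)\le I(-n)-\mathcal J(-n)\le c_0 .$$
By truncation and lower semicontinuity, $I\le\mathcal J+c_0$ everywhere. Both functions have minimum $0$, so $I=\mathcal J$.

**Step 4: the ceiling.** Upper bounds transfer because $\pi\le2\Pi$. Lower bounds transfer by (3.1) with $k$ large, since the elements of $\mathcal A\wedge\mathcal C_k$ lie below the ceiling. ∎

The metric $\rho$ does not detect tall, narrow peaks, so we need one more estimate. We write $\Pi+1$ for the law of $\eta+\mathbf 1_\Lambda$ under $\Pi$. Norms below are taken over $\Lambda$.

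**Lemma 3.3.** *For all $\varepsilon,M>0$ there is $k\ge1$ such that the set*
$$\mathcal U=\{\eta\text{ regular}:\ \|(|\eta-H|-k)_+\|_2\le2\varepsilon L\}$$
*has the following properties for every $r>0$.*

(a) *If $v\le k_0+1$ and $\mathcal J(v)\le M$, then* $\pi(\mathcal U,\ \rho(u_\eta,v)<r)\ge e^{-\mathcal J(v)L-o(L)}$.

(b) *The event that $\eta\notin\mathcal U$ or $|\{u_\eta>k_0+1\}|>r$ is contained in a union $\mathcal N\cup\mathcal I$. Here $\pi(\mathcal N)\le e^{-(M+1)L}$, and $\mathcal I$ is increasing with $(\Pi+1)(\mathcal I)\le e^{-cL}$ for some $c=c(\varepsilon,r)>0$.*

*Proof.* Let $\mathcal N$ be the event that $\eta$ is irregular or $N(\eta)>M'L$. Lemmas 2.1 and 2.2 give the required bound for $M'$ large. Off $\mathcal N$, for $k$ large,
$$\|(H-k-\eta)_+\|_2^2\le Ce^{-4\beta k}L\,N(\eta)\le\varepsilon^2L^2 .$$

Let $\mathcal I$ be the event that $\|(\eta-H-k)_+\|_2>\varepsilon L$ or $|\{u_\eta>k_0+1\}|>r$. A regular configuration on $\Lambda'$ with boundary height $H+k_0+1$ satisfies
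$$\|(\eta-H-k)_+\|_2\le\|\Gamma\|+\frac L{k-k_0-1},\qquad |\{u_\eta>k_0+1\}|\le\frac{\|\Gamma\|^2}{L^2}+o(1).$$
Under the normalization of $\mu_{k_0}$, Proposition 3.1 shows that $\|\Gamma\|\ge\varepsilon'L$ has exponentially small probability for each $\varepsilon'>0$. That measure dominates $\Pi$, so (b) follows once $k-k_0-1\ge2/\varepsilon$.

For (a), apply (3.1) with $\mathcal C_{k_0+1}$ to the regular $\eta$ with $\rho(u_\eta,v)<r/2$. The resulting configurations have profile within $r$ of $v$, and they satisfy $\|(\eta-H-k)_+\|_2\le\varepsilon L$. It remains to discard $\mathcal N$. ∎

## 4. Lower bounds on equilibration times

Fix $k$ with $\lambda=\lambda_k>2\tau_0$. Let $\mathcal S$ be the decreasing event $|\{u_\eta\ge k\}|\le t^c$, and let $\partial\mathcal S$ be the set of its states from which one update can leave it. An update changes this area by $O(b^2/L^2)$. Theorem 3 therefore gives
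$$\limsup L^{-1}\log\pi(\partial\mathcal S)\le-\inf\{\mathcal J(u):|\{u\ge k\}|=t^c\}. \tag{4.1}$$

### 4.1. Proof of Theorem 1: lower bound

Let $k_*=\max u_*$. The function $\Delta$ is nondecreasing up to $\lambda_c$ and decreasing afterwards. So we can choose $k\in\{k_*,k_*+1\}$ with $\Delta(\lambda_k)=\Delta_*$. Write $f=f_{\lambda_k}$.

By Lemma 2.3, the infimum in (4.1) is at least $f(t^c)-\min f$. The profiles $u_*\wedge(k-1)$ and $u_*\wedge(k-1)+\mathbf 1_{K_{t^p}}$ show that
$$\pi(\mathcal S)\ge e^{-(f(0)-\min f)L-o(L)},\qquad \pi(\mathcal S^c)\ge e^{-(f(t^p)-\min f)L-o(L)}.$$
Using (2.4),
$$T_{\rm REL}\ge\frac{\pi(\mathcal S)\pi(\mathcal S^c)}{\pi(\partial\mathcal S)}\ge e^{(f(t^c)-\max\{f(0),f(t^p)\})L-o(L)}=e^{\Delta_*L-o(L)} .$$
By (2.1), the same bound holds for $T_{\rm MIX}$. ∎

### 4.2. Proof of Theorem 2: lower bound

We may assume that $k=h-H$ is constant. If $|\{u\ge k\}|=t^c$, then for every $j>k$ we have $\mathcal F_j(\{u\ge j\})\ge f_\lambda(|\{u\ge j\}|)\ge0$. The infimum in (4.1) is thus at least $|W|/\lambda+\mathcal J(u_*\wedge(k-1))$, and so
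$$\pi(\partial\mathcal S)/\pi(\mathcal S)\le e^{-|W|L/\lambda+o(L)}.$$

The chain started from $0$ lies below the chain started from $\pi(\cdot\mid\mathcal S)$. The latter leaves $\mathcal S$ within $T$ steps with probability at most $T\pi(\partial\mathcal S)/\pi(\mathcal S)$. At time $\mathcal T_h$ we have $|\{u_\eta\ge k\}|\ge\frac45-o(1)$, whereas $t^c\le\frac14$. So the chain has left $\mathcal S$ by then. ∎

## 5. A bound using paths and separators

**Proposition 5.1.** *Let $\mathcal A$ be a set of pairs $(\eta,\eta')$ such that $\|(\eta-\eta')\mathbf 1_D\|_2\le R$ for every connected component $D$ of $\{\eta\ne\eta'\}$. Let $\mathcal B^+$ contain all hybrids of these pairs. Then for every bounded $g$,*
$$\sum_{(\eta,\eta')\in\mathcal A}\pi(\eta)\pi(\eta')\,(g(\eta)-g(\eta'))^2\le4L^4e^{2400\beta R}\,\pi(\mathcal B^+)\,\mathcal E(g).$$

We use a lattice version of the weighted planar separator theorem [13]. Its proof adapts the smallest-disc argument of [18].

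**Lemma 5.2.** *Let $D\subset\mathbb Z^2$ be finite and let $w:D\to(0,\infty)$. There is an ordering of $D$ in which every initial segment $S$ satisfies*
$$\sum_{x\in S,\ y\in D\setminus S,\ x\sim y}w_x\wedge w_y\le1200\|w\|_2 .$$

*Proof.* Normalize $\|w\|_2=1$, and call $\sum_{x\in S}w_x^2$ the weight of $S$. If one site has weight at least $0.01$, put it first, at a cost of at most $4$.

Otherwise take a smallest lattice square of weight at least $0.01$, and let $n\ge2$ be its side. The concentric square of side $3n$ is covered by $36$ squares of side $n-1$, so its weight is at most $0.36$. By Cauchy–Schwarz, the sum of $w$ over it is at most $3n$. Hence one of the $n$ concentric squares of sides $n+2,\dots,3n$ has a cut of cost at most $6$. List its inside before its outside.

In both cases each part that remains to be ordered has weight at most $0.99$. Induction finishes the proof, since $6+1200\sqrt{0.99}<1200$. ∎

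*Proof of Proposition 5.1.* Let $w=|\eta-\eta'|$. Order $\Lambda$ by a rule that depends only on $w$: list the components of $\{w>0\}$ one after another, each as in Lemma 5.2, and then the other sites. Exchange $\eta_x$ and $\eta'_x$ in this order.

At any stage, the total energy of the current pair $(\sigma,\sigma')$ has changed only on bonds $xy$ with exactly one exchanged endpoint. On such a bond it has changed by at most $2(w_x\wedge w_y)$. Only the current component contributes, so
$$\pi(\eta)\pi(\eta')\le e^{2400\beta R}\pi(\sigma)\pi(\sigma').$$

Let $\sigma^{x-}$ and $\sigma^{x+}$ be the first coordinate just before and just after the exchange at $x$. The function $P_xg$ takes the same value at both. By Cauchy–Schwarz,
$$(g(\eta)-g(\eta'))^2\le2L^2\sum_{x,\pm}(g-P_xg)^2(\sigma^{x\pm}).$$
Exchanges preserve $w$. So for fixed $x$ and sign, the map $(\eta,\eta')\mapsto(\sigma,\sigma')$ is injective. Summing, and using $\sigma'\in\mathcal B^+$, gives the claim. ∎

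## 6. Upper bounds on equilibration times

**Proposition 6.1.** *For all $M_0,\varepsilon>0$ there is $c>0$ such that the following holds for large $L$, with $T=\lceil e^{(\Delta_*+\varepsilon)L}\rceil$. Let $\nu\le e^{M_0L}\pi$ be a probability measure within total variation $e^{-L}$ of a law that is stochastically dominated by $\Pi+1$. Then $\|\nu P^T-\pi\|\le e^{-cL}$.*

### 6.1. Proof of Theorem 1: upper bound, assuming Proposition 6.1

We apply the proposition to two initial laws.

*(i) The law $\Pi+1$, with no ceiling.* Its density with respect to $\Pi$ is at most $e^{4\beta L}$.

*(ii) The law of $(\xi-1)_+$, where $\xi\sim\pi$.* The map $\xi\mapsto(\xi-1)_+$ does not increase $\mathcal H$. An image $\sigma$ has at most $2^{\#\{x\in\Lambda:\sigma_x=0\}}$ preimages, and this exponent is at most $e^{4\beta}N(\xi)$. By Lemma 2.1, conditioning on $N(\xi)\le ML$ with $M$ large changes the law by at most $e^{-L}$. The conditioned law has density $e^{O(L)}$.

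So both laws come within $e^{-cL}$ of equilibrium in $T$ steps. Now let $\eta(t)$ be the original chain, started anywhere.

Suppose that $\eta(t)\le\xi+j$, where $\xi\sim\Pi$ and $j\ge1$. From time $t$, run the chain started at $\xi+j$ with floor and boundary height $j-1$ and no ceiling. It stays above $\eta$, and it is a vertical shift of chain (i). Thus, except with probability $e^{-cL}$, we have $\eta(t+T)\le\xi'+j-1$ with $\xi'\sim\Pi$.

Suppose next that $\eta(t)\ge\xi-j$, where $\xi\sim\pi$ and $j\ge1$. Since $\eta(t)\ge0$, we also have $\eta(t)\ge(\xi-1)_+-(j-1)$. Compare with chain (ii), shifted down by $j-1$ together with its walls and boundary condition. Except with probability $e^{-cL}$, we get $\eta(t+T)\ge\xi'-(j-1)$ with $\xi'\sim\pi$.

Both hypotheses hold at time $0$ with $j=n^+$. By (2.1), at time $n^+T$ every mean height is therefore within $L^{-3}$ of its mean under $\pi$. The monotonically coupled chains from the two extreme states then differ with probability at most $2/L$. Hence $T_{\rm MIX}\le n^+T$. Since $\varepsilon$ is arbitrary, Theorem 1 follows. ∎

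### 6.2. Proof of Theorem 2: upper bound

Choose an integer $q$ with $\lambda/q\in(\lambda_c,2\lambda_c]$. Split $\Lambda$ into $q^2$ squares of side $L'=\lfloor L/q\rfloor-1$ by freezing the remaining heights at $0$. Lower the ceiling to $n^+\wedge L'$. These changes lower the chain.

Since $2e^{-4\beta}\lambda_c<2\tau_0$, Theorem 1 shows that each square mixes in time
$$e^{L'\Delta(\lambda/q)+o(L)}=e^{|W|L/\lambda+o(L)}.$$
By Theorem 3, at equilibrium a fraction $t^p(\lambda/q)-o(1)$ of its sites are pure with median at least $h$, with probability tending to $1$. For large $\beta$ we have $t^p(\lambda/q)\ge0.99$, because $\kappa/\tau_0^2\to0$ by Lemma B.2. So a fraction at least $0.99^2-o(1)>\frac9{10}$ of the heights are at least $h$. ∎

### 6.3. Proof of Proposition 6.1

**A time with small Dirichlet form.** Let $f_t=d(\nu P^t)/d\pi$, so that $f_t\le e^{M_0L}$. For any density $f$,
$$\operatorname{Ent}(f)-\operatorname{Ent}(P_xf)\ge\pi\bigl((\sqrt f-\sqrt{P_xf})^2\bigr)\ge\pi\bigl((\sqrt f-P_x\sqrt f)^2\bigr).$$
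By convexity, $\operatorname{Ent}(f_t)-\operatorname{Ent}(f_{t+1})\ge\mathcal E(\sqrt{f_t})$. So for some $t\le T$ the function $g=\sqrt{f_t}$ satisfies $\mathcal E(g)\le M_0L/T$. Since $\|\nu P^T-\pi\|\le C\sqrt{\operatorname{Var}_\pi g}$, it suffices to show that $\operatorname{Var}_\pi g\le e^{-cL}$.

**A finite cover.** Let $\delta>0$ be small, and let $M=M_0+1+\Delta_*$. Take $k$ and $\mathcal U$ from Lemma 3.3 with parameters $\delta,M$. Consider the compact sets
$$\mathcal K_0=\{u\le k_0+1:\mathcal J(u)\le M_0+1\}\ \subset\ \mathcal K=\{u\le k_0+1:\mathcal J(u)\le M\}.$$
They contain $u_*$. For $u\in\mathcal K$, choose $r_u\le(\delta/k)^2$ so that $\mathcal J\ge\mathcal J(u)-\delta$ on the closed ball of radius $4r_u$ about $u$.

Cover $\mathcal K_0$ by finitely many open balls $B_i=B(u_i,r_{u_i})$, $i\in I_0$, with centers in $\mathcal K_0$. Extend these to a finite cover of $\mathcal K$ by such balls. Put
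$$\mathcal B_i=\{\eta\in\mathcal U:u_\eta\in B_i\},\qquad \mathcal G=\bigcup_{i\in I_0}\mathcal B_i .$$

For some $r>0$, the balls indexed by $I_0$ cover the $3r$-neighborhood of $\mathcal K_0$. Truncation at $k_0+1$ does not increase $\mathcal J$. So if $\eta\notin\mathcal G$, then either $\eta\in\mathcal N\cup\mathcal I$, or $u_\eta$ is at distance at least $r$ from $\{\mathcal J\le M_0+1\}$.

This last event and $\mathcal N$ have $\pi$-probability at most $e^{-(M_0+1)L+o(L)}$. Domination by $\Pi+1$ is preserved by $P$, because $\Pi+1$ is stationary for the chain with floor and boundary height $1$ and no ceiling. Therefore
$$\pi(\mathcal G^c)+\pi(g^2;\mathcal G^c)\le e^{-cL}. \tag{6.1}$$

**One ball.** By Lemma 2.2, all but a negligible set of pairs in $\mathcal B_i\times\mathcal B_i$ have disagreement components of at most $4r_{u_i}L^2$ sites. On such a component $D$,
$$\|(\eta-\eta')\mathbf 1_D\|_2\le2k\sqrt{|D|}+4\delta L\le8\delta L .$$
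All hybrids have profile within $4r_{u_i}$ of $u_i$. By Theorem 3 and Lemma 3.3(a), the set of hybrids has probability at most $e^{2\delta L}\pi(\mathcal B_i)$. With $g_i=\pi(g\mid\mathcal B_i)$, Proposition 5.1 now gives
$$\pi\bigl((g-g_i)^2;\mathcal B_i\bigr)\le\Theta:=e^{C\delta L}\mathcal E(g)+e^{-\omega(L)}, \tag{6.2}$$
where $C$ depends only on $\beta$.

**Chaining.** If $v\in B_j\cap B_{j'}\cap\mathcal K$, then (6.2) and Lemma 3.3(a) imply
$$(g_j-g_{j'})^2\le\frac{4\Theta}{\pi(\mathcal B_j\cap\mathcal B_{j'})}\le\Theta\,e^{\mathcal J(v)L+o(L)} .$$
Fix a ball $B_{i_*}$ containing $u_*$, and let $i\in I_0$. Lemma 2.4 joins $u_i$ to $u_*$ by a path in $\mathcal K$ on which $\mathcal J\le\mathcal J(u_i)+\Delta_*$. So there is a chain of distinct balls from $B_i$ to $B_{i_*}$ in which consecutive balls share a point of this path.

The number of balls does not depend on $L$, and $\pi(\mathcal B_i)\le e^{-(\mathcal J(u_i)-2\delta)L}$. It follows that
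$$\pi\bigl((g-g_{i_*})^2;\mathcal G\bigr)\le\Theta\,e^{(\Delta_*+3\delta)L}.$$
For $\delta$ small in terms of $\varepsilon$, this is at most $e^{-\varepsilon L/2}$. Since $\pi(g^2)=1$, we get $g_{i_*}\le2$. Together with (6.1), this yields $\operatorname{Var}_\pi g\le e^{-cL}$. ∎

## 7. Proofs of Propositions 3.1 and 3.2

For a set $S$ of dual vertices, let $\mathsf P^S$ be the gas of small clusters in the box that avoid $S$. Without walls, the conditional law of the small clusters given $\Gamma$ is $\mathsf P^{V(\Gamma)}$.

For a function $a$ with values in $\mathbb Z\cup\{\infty\}$, let $F(a)=\{\tilde\eta\ge-a\}$. The following lemma, proved in Appendix A, measures the effect of the floor one site at a time.

**Lemma 7.1.** *Suppose that $\mathsf P^S(F(a))>0$.*

(a) *For all $x$ and all $j\ge0$,* $\ \mathsf P^S(\tilde\eta_x<-j\mid F(a))\le2e^{-4\beta(j+1)}$.

(b) *Fix $k\in\mathbb Z$. Let $x$ be farther than $2b$ from $S$ and from the boundary, and let $a\ge H+k$ on its window. Then raising $a_x$ from $j$ to $j'\le\infty$ multiplies $\mathsf P^S(F(a))$ by*
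$$\exp\bigl(p_j-p_{j'}+O(L^{-9/8})\bigr).$$
*Moreover, $\mathsf P^S(\tilde\eta_x>\frac12\log L\mid F(a))\le L^{-3}$.*

### 7.1. Proof of Proposition 3.1

Let $j=H+k$. By (2.3), $\Gamma=0$ with probability $1-o(1)$. Given this, impose the floor site by site. Use Lemma 7.1(a) at the $O(bL)$ sites near the boundary, and Lemma 7.1(b) elsewhere. The total cost is $e^{-9U(k)L-o(L)}$. The condition $\eta\le\log L$ on $\Lambda$ then holds with probability $1-o(1)$, and irregularity is negligible. This proves (a).

For (b) and (c), we may assume that $\|\Gamma\|\le L\log^2L$. Keep the floor only at sites that are farther than $2b$ from $V(\Gamma)$ and from the boundary, and where $\phi_\Gamma\in\{0,1\}$. Counting sites in $\Lambda'$, Lemma 7.1(b) gives
$$\mathsf P^{V(\Gamma)}(F(j+\phi_\Gamma))\le\exp\bigl(-p_j\,\#\{\phi_\Gamma=0\}-p_{j+1}\,\#\{\phi_\Gamma=1\}+o(L)\bigr).$$

We have $\#\{\phi_\Gamma\ne0\}\le3L\|\Gamma\|$. So for $k\ge k_0$ the right side is at most $e^{-9U(k)L+\|\Gamma\|+o(L)}$, and (2.3) gives (b).

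On $E_r(A)$ the right side is at most $e^{(-9U(k)+\lambda_{k+1}|A|+O(r))L+o(L)}$, and Lemma B.3 gives (c). ∎

### 7.2. Proof of Proposition 3.2

**Reader's guide.** We insert a step along a translate of $\partial A$. For a typical translate, most of the step is far from the floor and from all large clusters. There we let it fluctuate, using Lemma B.1, and pay $\tau$ per unit length. The rest is inserted deterministically. The area gain comes from the relaxed floor constraint inside $A$.

We may assume that $A$ is polygonal with closure in the interior of $Q$. The general case follows by polygonal approximation [21], Fatou's lemma and lower semicontinuity. Fix $k\ge1$ and $\varepsilon>0$. We take $n$ large, then $r$ small, and then $L\to\infty$.

Let $\mathscr G$ be the set of those $\Gamma$ that occur in a regular $\eta\ge0$ with $\rho(u_\eta,u)<r$. Then $\Pi(\Gamma\in\mathscr G)\ge e^{-I(u)L-o(L)}$.

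**Placing the step.** Let $A^L=LA\cap\mathbb Z^2$. Split the flow of $\mathbf 1_{A^L}$ into $m=O(L/n)$ dual paths of length at most $n$, running from $a_i$ to $b_i\ne a_i$. We can do this so that each $a_i$ is within $10n$ of boundedly many others and, by Lemma B.2,
$$\prod_iG(b_i-a_i)\ge e^{-(\operatorname{Per}(A)+\varepsilon)L}.$$

For $\Gamma\in\mathscr G$, at most $2rL^2$ sites are within $4b$ of $V(\Gamma)$ or have $\phi_\Gamma<H/2$. Call a path *bad* if its starting point touches such a site, and *good* otherwise. Averaging over translations in $[0,r^{1/4}L]^2$, we find one for which only $O(\sqrt r\,m)$ paths are bad. Apply it to $A^L$ and to the paths, keeping the same notation.

Apply Lemma B.1 to the good paths. Each tuple $\mathbf X$ gives a flow $Y$ and a set $S$. Let $Y^0$ be the sum of the bad paths, so that $\|Y^0\|=O(\sqrt rL)$. Then $Y+Y^0$ is divergence-free; let $\phi$ be its height function. The difference $\phi-\mathbf 1_{A^L}$ is $O(n)$, and it is supported within $3n$ of the starting points of good paths.

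To $\Gamma+Y+Y^0$ we add a family of small clusters that avoids $S'=V(\Gamma)\cup S$ and satisfies $F(\phi_\Gamma+\phi)$. The result is a nonnegative configuration on $\Lambda$.

**The floor.** We claim that
$$\mathsf P^{S'}(F(\phi_\Gamma+\phi))\ge\mathsf P^{V(\Gamma)}(F(\phi_\Gamma))\,\exp\Bigl(L\int_{A\cap\{|u|\le k\}}\lambda_{u+1}-\varepsilon L\Bigr). \tag{7.1}$$
To see this, let $D$ be the set of sites within $b$ of the starting point of a good path, and make three changes.

1. Raise $\phi_\Gamma$ to $\phi_\Gamma+\mathbf 1_{A^L}$. No site decreases the probability. By Lemma 7.1(b), each site of $A^L$ farther than $2b$ from $V(\Gamma)$ with $|\phi_\Gamma-H|\le k$ contributes $m_{\phi_\Gamma+1}+O(L^{-9/8})$ to its logarithm.
2. Drop the constraints on $D$, and replace $V(\Gamma)$ by $S'$. By (A.3), this loses at most a factor $2$.
3. Impose the constraints $\phi_\Gamma+\phi$ on $D$. There $\phi_\Gamma+\phi\ge H/2-O(n)$. By Lemma 7.1(a), the cost is $\exp(-O(b^2L^{1/2}))$.

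This proves (7.1).

**Summation.** By (A.1), requiring the small clusters to avoid $S$ as well as $V(\Gamma)$ multiplies their partition function by $e^{-\psi(S)+o(1)}$, with $\psi$ as in Appendix A. By Lemma B.1(ii) and (B.1),
$$\sum_{\mathbf X}e^{-\beta\|Y\|-\beta\|Y^0\|-\psi(S)}\ge e^{-(\operatorname{Per}(A)+2\varepsilon)L}.$$

A resulting configuration arises at most $L^22^me^{mn^{3/4}}\le e^{\varepsilon L}$ times. Indeed, we may specify the translation and the set of bad paths, and then use Lemma B.1(iii).

Discard the families of small clusters for which more than $L^{7/4}$ windows are over $1\%$ covered. By Appendix A, their $\mathsf P^{S'}$-probability is at most $\exp(-L^{3/2-o(1)})$, whereas $\hat\pi^0_\Lambda(\eta\ge0)\ge e^{-CL\log L}$. So their contribution is negligible.

The remaining configurations have profile within $O(r^{1/4})$ of $u+\mathbf 1_A$. Their $\Pi$-probability is at least
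$$\exp\Bigl(-L\Bigl[I(u)+\operatorname{Per}(A)-\int_{A\cap\{|u|\le k\}}\lambda_{u+1}+5\varepsilon\Bigr]\Bigr).$$
Apply the large deviation upper bound. Then let $r\to0$, $\varepsilon\to0$ and $k\to\infty$. ∎

## Appendix A. Peierls estimates and the cluster expansion

### A.1. Cluster expansion

The theorem of Kotecký and Preiss [20] provides, for large $\beta$, coefficients $\Phi(\mathbf C)$ indexed by finite sets of clusters with connected union. For every family $\mathscr P$ of allowed clusters in a box, and every dual vertex $a$,
$$\log Z(\mathscr P)=\sum_{\mathbf C\subset\mathscr P}\Phi(\mathbf C),\qquad \sum_{\mathbf C\text{ meets }a}|\Phi(\mathbf C)|\,e^{\|\mathbf C\|}\le1, \tag{A.1}$$
where $\|\mathbf C\|$ is the total mass.

Let $\psi(S)=\sum_{\mathbf C\text{ meets }S}\Phi(\mathbf C)$. Then $e^{-\psi(S)}$ is the $\hat\pi$-probability that no cluster meets $S$. So $\psi$ is increasing, and
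$$\psi(S\cup S')\le\psi(S)+|S'|,\qquad |\psi(S\cup S')-\psi(S)-\psi(S')|\le\sum_{a\in S}e^{-d(a,S')}. \tag{A.2}$$

The value $\tilde\eta_x$ depends only on the small clusters lying within distance $s$ of $x$. Suppose that two families of small clusters have the same members meeting the $3s$-neighborhood of a set $D\subset\Lambda'$. Write the law of the clusters within $s$ of $D$ as a ratio of partition functions, and use (A.1). This shows that
$$\text{the two laws of }\tilde\eta|_D\text{ agree up to a factor }1+O(L^{-10}). \tag{A.3}$$
The same computation compares the law of $\tilde\eta_x$, far from any forbidden small cluster, with that of $\eta_0$ under $\hat\pi$. Large clusters add an error $O(L^{-10})$ in total variation.

### A.2. Proof of Lemma 2.2

Each of our gases is stochastically dominated by the product measure in which $X$ is present with probability $e^{-\beta\|X\|}$. In the gas, $\zeta_x\le s^2$, since at most $s$ disjoint small clusters surround $x$. Consider three increasing variables:

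1. the indicator that more than $1\%$ of the window of $x$ is covered;
2. $(\zeta_x\wedge s^2)^4$;
3. for two independent copies, the indicator that a path of sites, each covered in some copy, joins $x$ to the boundary of its window.

Under the product measure, the second has mean at most $1/200$ for large $\beta$. The first then has mean at most $e^{-cb^2/s^2}$, by Hoeffding's inequality for variables with dependence range $O(s)$.

The third requires a chain of distinct clusters with adjacent or overlapping bounding boxes and total mass at least $cb$. A cluster of mass $m$ has at most $m^2C^{m'}$ such neighbors of mass $m'$, with $C$ absolute. A union bound gives mean at most $e^{-cb}$.

All three variables have polylogarithmic size and dependence range. By Hoeffding's inequality again, each sum over $x$ exceeds its mean by $L^{7/4}/4$ with probability at most $\exp(-L^{3/2-o(1)})$. Together with (2.3), this shows that irregularity has probability $O(e^{-L\log^2L})$ without walls.

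Under $\hat\pi^0_\Lambda$ we have $\eta\ge-\log L$ with probability at least $\frac12$ [5, Proposition 3.9]. Raising these configurations by $\lceil\log L\rceil$ gives $\hat\pi^0_\Lambda(\eta\ge0)\ge e^{-CL\log L}$. So all the exceptional events remain negligible under $\pi$.

Finally, let $x$ belong to a disagreement component with more than $(2b+1)^2$ sites. If $x$ is pure in both copies and the two medians agree, then the third indicator equals $1$. This proves the last assertion. ∎

### A.3. Proof of Lemma 7.1

Decompose the flow of $\tilde\eta$, without cancellation, into oriented simple cycles. If $\tilde\eta_x\le-j$, then at least $j$ negatively oriented cycles surround $x$, counted with multiplicity.

Deleting a given multiset of negative cycles is injective. It raises the heights, keeps the clusters small and away from $S$, and multiplies the weight by $e^{\beta\sum|\gamma|}$. So for any increasing event $F$,
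$$\mathsf P^S(\tilde\eta_x\le-j\mid F)\le e^{-4\beta j}\prod_{\gamma\text{ around }x,\ |\gamma|\ge6}\bigl(1-e^{-\beta(|\gamma|-4)}\bigr)^{-1}\le2e^{-4\beta j}.$$
This is (a).

For $x\ne y$, let $n(\gamma)$ be the number of these two sites that $\gamma$ surrounds. Then $|\gamma|-\frac52n(\gamma)\ge|\gamma|/6$. The same argument gives
$$\mathsf P^S(\tilde\eta_x\le-j,\ \tilde\eta_y\le-j\mid F)\le e^{-5\beta j}\prod_{n(\gamma)\ge1}\bigl(1-e^{-\beta|\gamma|/6}\bigr)^{-1}\le2e^{-5\beta j}. \tag{A.4}$$

For (b), condition first on the constraints outside the window of $x$. By revealing the clusters on which they depend and using Section A.1, we see that the law of $\tilde\eta_x$ is within $O(L^{-10})$ of that of $\eta_0$ under $\hat\pi$.

By (a), the constraints in the window fail with conditional probability $O(b^2/L)$. By (A.4), for $j\ge H+k$, the probability that $\tilde\eta_x<-j$ and some other constraint in the window fails is $O(b^2L^{-5/4})$. Hence, given all constraints off $x$, the event $\tilde\eta_x<-j$ has probability $p_j+O(L^{-9/8})$. This gives the first assertion. The second follows in the same way from $\hat\pi(\eta_0>\frac12\log L)=O(L^{-2\beta})$. ∎

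## Appendix B. Large deviations of a step

A *flow from $a$ to $b$* is a flow with divergence $\delta_a-\delta_b$. Put $w(X)=e^{-\beta\|X\|-\psi(V(X))}$. The modified partition function in the definition of $G$ is a sum over such flows. Isolating the component that contains the endpoints gives, for $a\ne b$,
$$G(b-a)=\sum_{X\text{ connected, from $a$ to $b$}}w(X).$$
A shortest path, together with the counting bound of Section 2.3, shows that for an absolute constant $C$,
$$e^{-(\beta+2)|v|_1}\le G(v)\le e^{-(\beta-C)|v|_1},\qquad \sum_{\|X\|\le2|v|_1}w(X)\ge\tfrac12G(v). \tag{B.1}$$

**Lemma B.1.** *Fix $M$ and let $n$ be large. Let $(a_i,b_i)_{i\le m}$ satisfy $0<|a_i-b_i|_1\le n$, with each $a_i$ within $10n$ of at most $M$ others. To each tuple $\mathbf X=(X_i)$ of connected flows from $a_i$ to $b_i$ of mass at most $2n$, one can assign flows $Y_i$ from $a_i$ to $b_i$ and a vertex set $S$ such that, with $Y=\sum_iY_i$:*

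(i) *$\|Y_i\|\le3n$, the set $V(Y_i)$ lies within $3n$ of $a_i$, and $S$ lies within $3n$ of $\{a_1,\dots,a_m\}$;*

(ii) $e^{-\beta\|Y\|-\psi(S)}\ge e^{-mn^{3/4}}\prod_iw(X_i)$;

(iii) *a given flow has the form $Y+R$ with $V(R)\cap S=\emptyset$ for at most $e^{mn^{3/4}}$ tuples.*

*Proof.* Translate the $X_i$ by independent uniform lattice vectors in $[0,n^{2/3}]^2$. Let $V_i$ be the translated vertex sets, and put
$$\Sigma=\sum_i\sum_{a\in V_i}\exp\Bigl(-d\Bigl(a,\bigcup_{j\ne i}V_j\Bigr)\Bigr).$$
A given pair of vertices from different flows contributes $O(n^{-4/3})$ in expectation, and each flow has $O(n)$ vertices. So we can fix translations with $\Sigma=O(mn^{2/3})$.

Let $S=\bigcup_iV_i$. Obtain $Y_i$ from the translate of $X_i$ by adding fixed shortest paths that restore its endpoints. Then (i) is clear, and (ii) follows from (A.2).

For (iii), we record the translations. For each $i$ we also record the vertices that $V_i$ shares with another $V_j$, and the values of the translated $X_i$ on the edges at these vertices. There are at most $\Sigma$ such vertices in total, so the number of records is $\exp(O(mn^{2/3}\log n))$.

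Given the record and $Y+R$, subtract the added paths. At an unshared vertex of $V_i$, the remaining flow equals the translate of $X_i$ on all four edges. Since $X_i$ is connected, we recover it by exploring from its source. ∎

**Lemma B.2.** *There is a norm $\tau$, invariant under the lattice symmetries, such that $-\log G(v)=\tau(v)+o(|v|)$. It satisfies $\tau(v)=(\beta+O(1))|v|_1$.*

*Proof.* Let $g=-\log G$. Lemma B.1 with $m=2$, together with (B.1), gives
$$g(v+v')\le g(v)+g(v')+C(|v|+|v'|)^{3/4}.$$
By the subadditive lemma of de Bruijn and Erdős [12], $g(nv)/n$ converges. The limit is homogeneous and subadditive, and (B.1) gives the stated bounds. The same inequality gives $|g(v+v')-g(v)|\le C|v'|+C|v|^{3/4}$, so the convergence is uniform in the direction. ∎

**Lemma B.3.** *For every measurable $A\subset Q$,*
$$\lim_{r\to0}\limsup_{L\to\infty}L^{-1}\log\hat\pi^0_{\Lambda'}(E_r(A))\le-\operatorname{Per}(A).$$

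*Proof.* By (2.3), we may assume that $\|\Gamma\|\le ML$ for an arbitrarily large fixed $M$. On $E_r(A)$, the rescaling of $\phi_\Gamma$ is then within $(M+1)\sqrt r$ of $\mathbf 1_A$ in $L^1$. If $\operatorname{Per}(A)=\infty$, this is impossible for small $r$, by lower semicontinuity of the total variation.

So let $\operatorname{Per}(A)<\infty$, and fix $\delta>0$. De Giorgi's structure theorem and the Vitali covering theorem [21] provide finitely many disjoint closed axis-parallel squares $R_i\subset(-1,2)^2$, of sides $l_i$, with the following properties. There is a half-plane $\mathbb H_i$ whose boundary passes through the center of $R_i$, cutting a chord with displacement $v_i$, and
$$|(A\triangle\mathbb H_i)\cap R_i|\le\delta^2l_i^2,\qquad \sum_i\tau(v_i)\ge\operatorname{Per}(A)-\delta,\qquad \sum_il_i\le C(A).$$

Take $r$ small. Consider the concentric lattice squares in $LR_i$ of side at least $(1-\delta)l_iL$. By averaging, one of them, $D_i$, satisfies
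$$\sum_{x\text{ touching }\partial D_i}|\phi_\Gamma-\mathbf 1_{L\mathbb H_i}|(x)\le C\delta l_iL, \tag{B.2}$$
where $\partial D_i$ is the dual circuit around $D_i$.

Let $\Gamma_i$ be the restriction of $\Gamma$ to the dual edges that separate two sites of $D_i$, and let $\Gamma_0=\Gamma-\sum_i\Gamma_i$. The restriction of the flow of $\mathbf 1_{L\mathbb H_i}$ to the same edges is a path from some $a_i$ to some $b_i$. With the chord suitably oriented, $|b_i-a_i-Lv_i|\le C\delta l_iL$.

Add to this path the flow of $(\phi_\Gamma-\mathbf 1_{L\mathbb H_i})\mathbf 1_{D_i}$. The result is a flow $Y_i$ from $a_i$ to $b_i$ that differs from $\Gamma_i$ only on $\partial D_i$. Let $T_i$ be the set of vertices of $\partial D_i$ in $V(\Gamma)\cup V(Y_i)$. By (B.2), both $\|Y_i-\Gamma_i\|$ and $|T_i|$ are at most $C\delta l_iL$.

Let $X_i$ be the component of $Y_i$ that contains $a_i$ and $b_i$. The squares are at distance of order $L$ from one another and from the boundary of $\Lambda'$. Hence (A.1), (A.2) and the monotonicity of $\psi$ give
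$$\hat\pi^0_{\Lambda'}(\Gamma)\le e^{-\beta\|\Gamma\|-\sum_i\psi(V(\Gamma_i))+o(1)}\le e^{C\delta L}\,e^{-\beta\|\Gamma_0\|}\prod_iw(X_i)\,e^{-\beta\|Y_i-X_i\|}.$$

The squares $D_i$, together with $\Gamma_0$ and the $Y_i$, determine $\Gamma$. There are at most $e^{C\delta\log(1/\delta)L}$ choices of the $D_i$ and $T_i$. Every component of $\Gamma_0$ or of $Y_i-X_i$ is a large cluster or meets $\bigcup_iT_i$. So, given the $T_i$, the sum over these flows contributes at most $e^{C\delta L}$.

The sum over $X_i$ contributes at most $G(b_i-a_i)$. By Lemma B.2, the total is at most
$$\exp\bigl(-L[\operatorname{Per}(A)-C\delta\log(1/\delta)]\bigr).$$
Letting $\delta\to0$ completes the proof. ∎
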